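\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\def\ds{\displaystyle}
\newtheorem{theorem}{Theorem}
\def\CC{{\mathbb C}}
\def\NN{{\mathcal N}}
\def\DD{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\db{\bar\partial}
\def\dist{\operatorname{dist}}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\title[The Bergman metric and the $\bar\partial$-Neumann spectrum]
{The Bergman metric and the spectrum of the $\bar\partial$-Neumann Laplacian on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On an arbitrary bounded convex domain in $\CC^n$, the Bergman metric
determines every eigenvalue of the $\db$-Neumann Laplacian up to a
factor depending only on $n$. We prove this and deduce that
M\'etivier's Weyl law, with the value $+\infty$ allowed, holds on all
smooth bounded convex domains, with no assumption on the Levi form or
the type. For $(0,n-1)$-forms, hence in $\CC^2$, it holds without any
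boundary regularity. In lower degrees it can fail if there are edges.
\end{abstract}

\maketitle

Let $D\subset\CC^n$, $n\ge2$, be a bounded pseudoconvex domain with
Bergman kernel $K_D(z)$ on the diagonal. Its Bergman metric $B_D(z;X)$
is the square root of the Hermitian form $g(z)=\partial\db\log K_D(z)$.
We write $\mu_1(z)\le\dots\le\mu_n(z)$ for the eigenvalues of $g(z)$,
and $\delta(z)=\dist(z,\partial D)$.

For a $(0,q)$-form $u=\sum'u_Jd\bar z_J$ put $|u|^2=\sum'|u_J|^2$. The
$\db$-Neumann Laplacian $\Box_q$ is the self-adjoint operator of the
form $Q(u)=\|\db u\|^2+\|\db^*u\|^2$ on
$\operatorname{dom}\db\cap\operatorname{dom}\db^*$. Let $E_\lambda$ be
its spectral projection for $[0,\lambda]$, and let
$\NN_q(\lambda)\le\infty$ be the rank of $E_\lambda$.

Suppose that near $p\in\partial D$, in unitary coordinates
$(\zeta,w)\in\CC^{n-1}\times\CC$ centered at $p$, the domain is given by
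$$\Imm w>H(\zeta,\Ree w)+o(|\zeta|^2+|\Ree w|^2),$$
where $H$ is a real quadratic form. We then call $p$ {\it regular}. The
Levi eigenvalues $\kappa_1\le\dots\le\kappa_{n-1}$ at $p$ are those of
$(\partial^2H/\partial\zeta_j\partial\bar\zeta_k)$. By Alexandrov's
theorem \cite{EG}, almost every boundary point of a convex domain is
regular with respect to the surface measure $\sigma$. For
$1\le q\le n-1$ set
$$w_q(p)=\int_0^\infty\sum_{|J|=q}e^{-s\kappa_J}\prod_{j=1}^{n-1}
\frac{s\kappa_j}{1-e^{-s\kappa_j}}\,ds,\qquad
\kappa_J=\sum_{j\in J}\kappa_j.$$
Here $J\subset\{1,\dots,n-1\}$, and a factor with $\kappa_j=0$ is read
as $1$. If $\kappa_q=0$, then $w_q=\infty$. Otherwise $w_q$ is
comparable to $\kappa_q^{q-n}\kappa_{q+1}\cdots\kappa_{n-1}$. Finally, put
$$W_q(D)=\frac1{\pi^nn!}\left(\binom nq|D|+
\frac14\int_{\partial D}w_q\,d\sigma\right)\in(0,\infty].$$

Nikolov and Pflug \cite{NP1} showed that, at a convex boundary point,
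$B_D(z;X)$ blows up unless the boundary contains a disc through that
point in the direction $X$. On a convex domain such discs also govern
the spectrum. By Fu and Straube \cite{FS}, $\Box_q$ has compact
resolvent exactly when $\partial D$ contains no $q$-dimensional analytic
disc, and by Zimmer \cite{Zim} this is equivalent to $\mu_q\to\infty$.
These results do not say where the eigenvalues are. For strongly
pseudoconvex domains that question was answered by M\'etivier
\cite{Met}. In our normalization his result reads as follows.

\begin{theorem} If $D$ is smooth and strongly pseudoconvex, and
$1\le q\le n-1$, then
$$\lim_{\lambda\to\infty}\lambda^{-n}\NN_q(\lambda)=W_q(D).\leqno{(1)}$$
\end{theorem}

M\'etivier's work, like the recent \cite{HMZ}, relies on condition
$Z(q)$, which here means $\kappa_q>0$. For weakly pseudoconvex domains,
Fu \cite{Fu} proved that in $\CC^2$ finite type is equivalent to
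polynomial growth of $\NN_1$. Related results concern subellipticity
\cite{Sar} and Toeplitz operators \cite{Toe}. We know of no earlier
matching upper and lower bounds for $\NN_q$, and no asymptotic formula,
on a general class of weakly pseudoconvex domains.

We obtain both for convex domains. Put
$$V_q(\lambda)=\int_{\{\mu_q\le\lambda\}}\prod_{j=1}^n(\lambda+\mu_j)\,dV.$$

\begin{theorem} There is a constant $C$, depending only on $n$, such
that for every bounded convex domain $D\subset\CC^n$, every
$1\le q\le n$ and every $\lambda>0$,
$$V_q(\lambda/C)\le\NN_q(\lambda)\le V_q(C\lambda).$$
\end{theorem}

Thus the $k$-th min-max value of $\Box_q$ equals
$\inf\{\lambda:V_q(\lambda)\ge k\}$ up to the factor $C$, uniformly in
$k$ and $D$.

\begin{theorem} Let $D\subset\CC^n$ be a bounded convex domain and let
$1\le q\le n-1$.

{\rm(a)} $\ds\liminf_{\lambda\to\infty}\lambda^{-n}\NN_q(\lambda)\ge W_q(D)$.

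{\rm(b)} If $q=n-1$, or if $\partial D$ is $C^\infty$, then {\rm(1)}
holds. In particular, in these cases $\NN_q(\lambda)=O(\lambda^n)$ if
and only if $w_q$ is integrable.

{\rm(c)} For $q\le n-2$, {\rm(1)} fails on some finite intersections of
balls.
\end{theorem}

For example, every bounded convex domain in $\CC^2$ satisfies
$$\lim_{\lambda\to\infty}\frac{\NN_1(\lambda)}{\lambda^2}=
\frac{|D|}{\pi^2}+\frac1{48}\int_{\partial D}\frac{d\sigma}{\kappa_1}.$$
We do not determine the correction to (1) for nonsmooth boundaries when
$q\le n-2$.

The proofs do not use Theorem 1. Counting eigenvalues by boxes is the
idea of Fefferman and Phong \cite{Fef}. The adapted coordinates come
from \cite{McN,NP2}, the use of bounded plurisubharmonic weights from
\cite{Cat}, and the test forms are modeled on those of \cite{FS}.
Scaling to a quadric, where the spectrum consists of Landau levels, is
familiar from \cite{Met,Ber}.

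{\bf Proof of Theorem 2.} In this proof $c,C>0$ depend only on $n$.
Sets $S,S'$ are called comparable if $cS\subset S'\subset CS$. Let
$d(z;X)$ be the supremum of the $r$ such that $z+\tau X\in D$ for all
complex $|\tau|<r$. We use the estimate \cite{NP2,NPZ}
$$c\le B_D(z;X)\,d(z;X)\le C,\qquad z\in D,\ X\ne0.\leqno{(2)}$$
Define the balanced convex sets
$$I(z)=\{X:d(z;X)>1\},\qquad
I_\lambda(z)=\{X\in I(z):|X|<\lambda^{-1/2}\},$$
and put $G=g+\lambda\operatorname{Id}$. By (2), $I(z)$ and
$I_\lambda(z)$ are comparable to the unit balls of $g(z)$ and $G(z)$.
In particular, $|I_\lambda(z)|\det G(z)\asymp1$. Convexity gives, for
$0<\eta<1$ and $x\in z+\eta I(z)$,
$$(1-\eta)I(z)\subset I(x)\subset(1+\eta)I(z),\leqno{(3)}$$
and hence the same inclusions for $I_\lambda$.

Let $M_\eta f(z)$ be the mean of $f$ over $z+\eta I_\lambda(z)$. By (3)
and Fubini's theorem, if $f\ge0$ and $\eta\le1/2$, then
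$$\int_FM_\eta f\le C\int_{F^*}f,\qquad
\int_Df\le C\int_DM_{1/4}f,\leqno{(4)}$$
where $F\subset D$ and $F^*=\bigcup_{z\in F}(z+\eta I_\lambda(z))$.

Given $z\in D$, choose an orthonormal basis $e_n,\dots,e_1$
successively, so that $z+\tau_je_j$ is a boundary point nearest to $z$
in $z+\{e_{j+1},\dots,e_n\}^\perp$. Then $\tau_1\ge\dots\ge\tau_n$. Let
$\zeta_j$ be the corresponding coordinates centered at $z$. A supporting
hyperplane at $z+\tau_je_j$ gives a linear form $\ell_j$ with
$$\Ree\ell_j<1\ \hbox{on }D,\qquad
\ell_j=\frac{\zeta_j}{\tau_j}+\sum_{k>j}b_{jk}\frac{\zeta_k}{\tau_k},
\quad|b_{jk}|\le1.\leqno{(5)}$$
Indeed, $D$ contains the ball of radius $\tau_j$ in the span of
$e_1,\dots,e_j$, as well as the discs of radii $\tau_k$ in the
directions $e_k$. Hence $\max|\zeta_j|/\tau_j\le C\max|\ell_j|$. It
follows that $I(z)$ is comparable to the polydisc with radii $\tau_j$,
and that $\mu_j(z)\asymp\tau_j^{-2}$.

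The upper bound rests on the next two results. We write
$|\bar\nabla u|^2=\sum'_J\sum_k|\partial u_J/\partial\bar z_k|^2$.

\begin{theorem} For every $(0,q)$-form $u$ in the domain of $Q$ and
every $\lambda>0$,
$$\|\bar\nabla u\|^2\le Q(u),\qquad
\lambda\int_{\{\mu_q\ge\lambda\}}|u|^2\le CQ(u).$$
\end{theorem}

{\bf Proof of Theorem 4.} On a smooth bounded pseudoconvex domain one
has the basic estimates \cite[Chapter 2]{Str}
$$\|\bar\nabla u\|^2\le Q(u),\qquad
\int e^\varphi{\sum_K}'\sum_{j,k}\varphi_{j\bar k}u_{jK}\overline{u_{kK}}
\le Q(u)\leqno{(6)}$$
for $\varphi\le0$ of class $C^2$ on the closure.

We recall why (6) remains true on $D$ for smooth plurisubharmonic
$\varphi\le0$. Exhaust $D$ by smooth convex domains $D_\nu$. Let $S_\nu$
be their canonical solution operators, which are uniformly bounded, and
let $P_\nu$ be the projections onto $\ker\db$. Put $f=\db^*u$ and
$u_\nu=S_\nu\db u+S_\nu^*f$. On $D_\nu$ we have $\db u_\nu=\db u$ and
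$\db^*u_\nu=f-P_\nu f$, so $Q(u_\nu)\le Q(u)$. Weak limits of $P_\nu f$
are $\db$-closed on $D$, hence orthogonal to $f$. Therefore
$\|P_\nu f\|^2=\langle P_\nu f,f\rangle\to0$. So any weak limit of the
$u_\nu$, extended by zero, has the same $\db$ and $\db^*$ as $u$, and
thus equals $u$. Now (6) follows by lower semicontinuity.

It remains to construct a weight. If $\mu_q(z)\ge\lambda$, put
$$f_z=\prod_{j=1}^n(2-\ell_j)^{-1},\qquad
h_z=\lambda(|\zeta_q|^2+\dots+|\zeta_n|^2).$$
On $D$ we have $|2-\ell_j|\ge\max(1,|\ell_j|)$. Moreover,
$\tau_j\le C\lambda^{-1/2}$ for $j\ge q$. Thus
$|f_z|\le\min(1,Ch_z^{-1/2})$. Choose $b=b(n)$ so that
$|f_z|\le e^{-n-3}$ where $h_z\ge b$, and define
$$\psi_z=\log|f_z|+\frac{h_z}{2b}\quad\hbox{on }D\cap\{h_z<2b\}.$$
Then $\psi_z\le1$, $\psi_z(z)>-n$, and $\psi_z\le-n-2$ where
$h_z\ge b$. The complex Hessian of $\psi_z$ is nonnegative, and the sum
of its $q$ smallest eigenvalues is $\lambda/(2b)$.

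Cover a compact set $F\subset\{\mu_q\ge\lambda\}$ by finitely many sets
$\{\psi_z>-n\}$. Let $\psi$ be the regularized maximum
\cite[I.5.18]{Dem}, with parameter $1/3$, of these $\psi_z$ and the
constant $-n-1$. A function $\psi_z$ does not contribute where
$h_z\ge b$. So $\psi$ is smooth and plurisubharmonic on $D$, and
$-n-1\le\psi\le2$. On $F$ the constant does not contribute, and the
Hessian of $\psi$ dominates a convex combination of the Hessians of the
$\psi_z$. Now (6) with $\varphi=\psi-2$ gives
$\lambda\int_F|u|^2\le CQ(u)$. Since $F$ is arbitrary, Theorem 4 follows.
\qed

Let $k_z$ be the characteristic function of $z+\eta I_\lambda(z)$
divided by the volume of this set. If $(u_i)$ is an orthonormal basis of
the range of $E_\lambda$, put
$$m(z)=\sum_i|M_\eta u_i(z)|^2={\sum_J}'\|E_\lambda(k_zd\bar z_J)\|^2.$$
The second expression shows that
$$m(z)\le C\eta^{-2n}\det G(z).\leqno{(7)}$$

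\begin{theorem} Let $\eta\le1/2$ and $a\ge1$ be such that
$\varepsilon=C(\eta+a^{-1/2})<1$. Then
$$\int_Dm\le(1+C\eta)^2\NN_q(\lambda),\qquad
(1-\varepsilon)^2\NN_q(\lambda)\le\int_{\{\mu_q\le a\lambda\}}m.$$
\end{theorem}

{\bf Proof of Theorem 5.} Let $u$ be a unit vector in the range of
$E_\lambda$. It is smooth in $D$, and $Q(u)\le\lambda$. Put
$u^\sharp(x)=\sup\{|du(x)X|:X\in I_\lambda(x)\}$.

Fix $z$ and pass to linear coordinates in which $G(z)$ is the identity.
Take a cutoff function $\chi$ with bounded gradient, equal to $1$ on
$z+\frac14I_\lambda(z)$ and vanishing outside $z+\frac12I_\lambda(z)$.
The identity $\|\partial(\chi u_J)\|=\|\db(\chi u_J)\|$ in these
coordinates gives
$$M_{1/4}\big((u^\sharp)^2\big)(z)\le
CM_{1/2}\big(|u|^2+\lambda^{-1}|\bar\nabla u|^2\big)(z).$$
By (4) and Theorem 4, $\|u^\sharp\|\le C$. Integration along rays from
$z$, together with (3), gives
$$|u-M_\eta u|^2\le4\eta\int_0^\eta M_s\big((u^\sharp)^2\big)\,ds.$$
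Hence $\|u-M_\eta u\|\le C\eta$, again by (4). Theorem 4 also gives
$\int_{\{\mu_q>a\lambda\}}|u|^2\le C/a$. So the norm of $M_\eta u$ is at
most $1+C\eta$ on $D$, and at least $1-\varepsilon$ on
$\{\mu_q\le a\lambda\}$. Square, and sum over the $u_i$.
\qed

Taking $\varepsilon\le1/2$ and using (7), we get
$\NN_q(\lambda)\le CV_q(C\lambda)$.

For the lower bound, choose a maximal family of disjoint sets
$z_i+\frac18I_\lambda(z_i)$ with $\mu_q(z_i)\le\lambda$. By (3), the
sets $z_i+\frac12I_\lambda(z_i)$ cover $\{\mu_q\le\lambda\}$, and the
integral of $\det G$ over each of them is at most $C$. Hence the family
has at least $cV_q(\lambda)$ members.

Fix $z=z_i$ and use the coordinates of (5). Let $s\ge q$ be the last
index with $\mu_s(z)\le\lambda$. Then $I_\lambda(z)$ is comparable to
the polydisc with radii $\lambda^{-1/2}$ for $j\le s$, and $\tau_j$ for
$j>s$. Rescaling a fixed bump function, radial in each variable, we find
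$\chi\ge0$ supported in $z+\frac18I_\lambda(z)$ such that
$$\gamma_i=\chi\,d\bar\zeta_1\wedge\dots\wedge d\bar\zeta_q$$
satisfies $\|\gamma_i\|=1$, $\int\chi\ge c|I_\lambda(z)|^{1/2}$ and
$\|\db^*\gamma_i\|^2\le C\lambda$. The last bound holds because only
derivatives in $\zeta_1,\dots,\zeta_q$ occur.

Let $\theta=\theta_0(\sqrt\lambda\,\zeta_1,\dots,\sqrt\lambda\,\zeta_s)$,
where $\theta_0\in C_0^\infty(\CC^s)$ is fixed and equals $1$ on the unit
ball. The form
$$\alpha=\prod_{j>s}(2-\ell_j)^{-2}\;\db(\theta\bar\zeta_1)\wedge
d\bar\zeta_2\wedge\dots\wedge d\bar\zeta_q$$
is $\db$-closed on $D$. Using $\ell_{s+1},\dots,\ell_n$ as variables of
integration, we get
$\|\alpha\|^2\le C\lambda^{-s}\prod_{j>s}\tau_j^2\le C|I_\lambda(z)|$.
The mean value property gives
$\langle\alpha,\gamma_i\rangle=4^{s-n}\int\chi$. Hence
$\|P\gamma_i\|^2\ge c_0=c_0(n)>0$, where $P$ is the projection onto
$\ker\db$.

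Take any $L$ of the orthonormal forms $\gamma_i$. The compression of $P$
to their span has eigenvalues in $[0,1]$ and trace at least $c_0L$. So
$\|P\gamma\|^2\ge\frac{c_0}2\|\gamma\|^2$ on a subspace of dimension at
least $c_0L/2$. Since $\db^*P\gamma=\db^*\gamma$ and the supports are
disjoint, on this subspace we have
$$Q(P\gamma)=\|\db^*\gamma\|^2\le C\lambda\|P\gamma\|^2.$$
Therefore $\NN_q(C\lambda)\ge cV_q(\lambda)$.

Finally, $V_q(a\lambda)\ge(a/2)^qV_q(\lambda)$ for $a\ge1$. So the
factors in front of $V_q$ can be absorbed in its argument, and Theorem 2
is proved.
\qed

{\bf Remark.} Integrating Theorem 2 against $\lambda^{-p-1}d\lambda$
shows that $\Box_q^{-1}$ belongs to the Schatten class $S_p$ if and only
if $p>n$ and
$$\int_D\mu_q^{q-p}\mu_{q+1}\cdots\mu_n\,dV<\infty.$$
Moreover, the bottom of the essential spectrum of $\Box_q$ is comparable
to $\liminf_{z\to\partial D}\mu_q(z)$. Indeed, $V_q(\lambda)$ is finite
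below this number, and above it $V_q(C\lambda)=\infty$ by (3).

{\bf Proof of Theorem 3.} We begin with (c). For small $\epsilon>0$, let
$D$ be the intersection of the $4n$ unit balls with centers
$\pm(1-\epsilon)e_j$ and $\pm i(1-\epsilon)e_j$, where $(e_j)$ is now the
standard basis. It lies between the cubes of half-sides
$\epsilon-C\epsilon^2$ and $\epsilon$. All $\kappa_j$ equal $1/2$ almost
everywhere, so $W_q(D)\le C\epsilon^{2n-1}$.

Consider the two faces whose normals are close to $e_1$ and $e_2$. For
large $\lambda$, take the points whose distances to both faces lie in
$[1/\lambda,2/\lambda]$, and whose real coordinates other than
$\Ree z_1,\Ree z_2$ have modulus below $\epsilon/2$. They fill a volume
of at least $c\epsilon^{2n-2}\lambda^{-2}$. By (2), at these points
$\mu_{n-2}\le C\lambda$ and $\mu_{n-1}\ge c\lambda^2$. For $q\le n-2$,
Theorem 2 now gives
$\liminf\lambda^{-n}\NN_q(\lambda)\ge c\epsilon^{2n-2}$. This exceeds
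$W_q(D)$ when $\epsilon$ is small.

We turn to (a) and (b). From here on constants may depend on $D$. Assume
that $0\in D$, let $\varrho$ be the Minkowski functional of $D$, and put
$t=1-\varrho$. The function $t$ is concave and $t\asymp\delta$. Write
$z=(1-t)p$ with $p\in\partial D$. Then
$$dV=(1-t)^{2n-1}h_p\,dt\,d\sigma(p),\leqno{(8)}$$
where $h_p$ is the distance from $0$ to the tangent hyperplane at $p$.

Parts (a) and (b) will be derived from two further theorems. The first
computes the pointwise limits of $m$. The second shows that no mass is
lost at depths much smaller than $1/\lambda$.

\begin{theorem} Fix $\eta\le1/2$ and let $\lambda\to\infty$.

{\rm(i)} For every $z\in D$, $\lambda^{-n}m(z)$ tends to a constant
$m_\eta\le\binom nq/(\pi^nn!)$, and $m_\eta$ tends to this bound as
$\eta\to0$.

{\rm(ii)} If $p$ is regular and $s>0$, then
$\lambda^{-n-1}m((1-s/\lambda)p)$ has a limit $m_\eta(p,s)$. There is a
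decreasing function $e_p$ such that
$$m_\eta(p,s)\le e_p((1-\eta)h_ps),\qquad
\liminf_{\eta\to0}m_\eta(p,s)\ge e_p(h_ps),$$
$$\int_0^\infty e_p(y)\,dy=\frac{w_q(p)}{4\pi^nn!}.$$
\end{theorem}

\begin{theorem} Suppose that $W_q(D)<\infty$, and that $q=n-1$ or
$\partial D$ is $C^\infty$. Then
$$\lim_{R\to\infty}\limsup_{\lambda\to\infty}\lambda^{-n}
\int_{\{\mu_q\le\lambda,\ \lambda t\le1/R\}}\det G\,dV=0.$$
\end{theorem}

For $R>1$ and large $\lambda$, divide $D$ into the four sets
$$\{t\ge1/R\},\quad\{R/\lambda<t<1/R\},\quad
\{1/R<\lambda t\le R\},\quad\{\lambda t\le1/R\}.$$
Apply Fatou's lemma to $\lambda^{-n}\int m$ on the first and the third
set, using (8), the substitution $t=s/\lambda$ and Theorem 6. Then let
$R\to\infty$ and $\eta\to0$. The first inequality of Theorem 5 gives (a).

To prove (b), we may assume by (a) that $W_q(D)<\infty$. Fix $\eta$ and
$a$ as in Theorem 5. By (2), always $\mu_n\le Ct^{-2}$. If $\partial D$
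is smooth, an interior tangent ball gives $\mu_{n-1}\le C/t$. So in both
cases of (b), (7) yields
$$m\le C_{\eta,a}(\lambda+t^{-1})^{n-1}(\lambda+t^{-2})
\quad\hbox{on }\{\mu_q\le a\lambda\}.\leqno{(9)}$$
We integrate $m$ over the parts of $\{\mu_q\le a\lambda\}$ that lie in
the four sets. By (9), the second part contributes at most
$C_{\eta,a}\lambda^n/R$. By (7) and Theorem 7, applied with $a\lambda$ in
place of $\lambda$, the fourth part is also negligible as $R\to\infty$.
On the first and the third part, (9) shows that $\lambda^{-n}m$ and
$\lambda^{-n-1}m$, respectively, are bounded. So the reverse Fatou lemma
applies there. Theorems 5 and 6 now give
$$(1-\varepsilon)^2\limsup_{\lambda\to\infty}\lambda^{-n}\NN_q(\lambda)
\le\frac{W_q(D)}{1-\eta}.$$
Letting $\eta\to0$ and $a\to\infty$ proves (b).

{\bf Proof of Theorem 6.} We prove (ii) first. Use the coordinates
$(\zeta,w)$ at $p$, chosen so that the Levi form is diagonal, and put
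$H_0(\zeta)=H(\zeta,0)$. Let $D_\lambda$ be the image of $D$ under
$(\zeta,w)\mapsto(\sqrt\lambda\,\zeta,\lambda w)$. These domains lie in
$\{\Imm w>0\}$, and their boundaries converge locally uniformly to that
of
$$D_\infty=\{y>0\},\qquad y=\Imm w-H_0(\zeta).$$
Dilate the coefficients of forms unitarily, keeping the frame
$d\bar\zeta_j,d\bar w$. Then $\lambda^{-1/2}\db$ becomes
$d_\lambda=\db_\zeta+\sqrt\lambda\,\db_w$. The operator
$\DD_\lambda=d_\lambda+d_\lambda^*$, acting on forms of all degrees, is
self-adjoint, and $\DD_\lambda^2$ corresponds to $\Box/\lambda$. We extend
all forms by zero to $\CC^n$.

Let $\HH$ be the space of $L^2$ forms on $D_\infty$ that do not contain
$d\bar w$ and are holomorphic in $w$. Let $\Pi$ be the orthogonal
projection onto $\HH$, and put $\DD=\db_\zeta+\db_\zeta^*$ on $\HH$,
where $\db_\zeta$ has its maximal domain. By the Paley--Wiener theorem,
$$u=\frac1{\sqrt{2\pi}}\int_0^\infty e^{i\xi w}\hat u(\zeta,\xi)\,d\xi,
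\qquad\|u\|^2=\int_0^\infty\!\!\int_{\CC^{n-1}}|\hat u|^2
e^{-2\xi H_0}\,dV\frac{d\xi}{2\xi}\leqno{(10)}$$
for $u\in\HH$. This represents $\DD^2$ as the direct integral of the
$\db$-Laplacians $\Box^\xi$ on $\CC^{n-1}$ with weights $e^{-2\xi H_0}$.
By cutting off and mollifying, the forms with
$\hat u\in C_0^\infty(\CC^{n-1}\times(0,\infty))$ are a core for
$\db_\zeta$. These forms and their $\db_\zeta$ are square-integrable on
the whole of $\{\Imm w>0\}$.

We claim that, for every $L^2$ form $f$ on $\CC^n$,
$$(\DD_\lambda\pm i)^{-1}(f|_{D_\lambda})\to(\DD\pm i)^{-1}\Pi f
\quad\hbox{in }L^2(\CC^n).\leqno{(11)}$$
Denote the left side by $u_\lambda$. The forms $u_\lambda$,
$d_\lambda u_\lambda$, $d_\lambda^*u_\lambda$ are bounded. Let
$u,\alpha,\beta$ be their weak limits along a sequence. They vanish
outside $D_\infty$, and $\alpha+\beta\pm iu=f$ on $D_\infty$.

By the first inequality of Theorem 4, which is trivial in degree $0$, we
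have $\|\partial u_\lambda/\partial\bar w\|_{D_\lambda}=O(\lambda^{-1/2})$.
So $u$ is holomorphic in $w$ on $D_\infty$. Next consider the identity
$$\langle u_\lambda,d_\lambda v\rangle=
\langle d_\lambda^*u_\lambda,v\rangle.\leqno{(12)}$$
Taking $v\in C_0^\infty(\CC^n)$ and dividing by $\sqrt\lambda$, we get
$\langle u,\db_wv\rangle=0$. So the coefficients of the terms of $u$ that
contain $d\bar w$ are antiholomorphic in $w$ on all of $\CC^n$. Being
square-integrable, they vanish. Thus $u\in\HH$.

The part of $\alpha$ without $d\bar w$ is $\db_\zeta u$, so
$\Pi\alpha=\db_\zeta u$. Taking $v$ in the above core in (12) gives
$\Pi\beta=\db_\zeta^*u$. Hence $(\DD\pm i)u=\Pi f$, and (11) holds weakly.
Since $\|u_\lambda\|^2=|\Imm\langle f,u_\lambda\rangle|\to
|\Imm\langle f,u\rangle|=\|u\|^2$, it holds in norm.

By the Stone--Weierstrass theorem, (11) extends from resolvents to all
continuous functions vanishing at infinity. The operator $\Box^\xi$ is
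unitarily equivalent to $\xi\Box^1$. So $1$ is an eigenvalue of
$\Box^\xi$ for at most countably many $\xi$, and it is not an eigenvalue
of $\DD^2$. Consequently, if $f_\lambda\to f$ in $L^2$, then
$$\|{\bf1}_{[0,1]}(\DD_\lambda^2)(f_\lambda|_{D_\lambda})\|\to
\|{\bf1}_{[0,1]}(\DD^2)\Pi f\|.\leqno{(13)}$$

The dilates of $z=(1-s/\lambda)p$ tend to a point $Z$ with $y(Z)=h_ps$.
The dilates of $I_\lambda(z)$ are uniformly bounded and converge to
$$I_\infty=\{X:Z+\tau X\in D_\infty\hbox{ for }|\tau|\le1,\ |X_\zeta|<1\}.$$
Let $(v_i)$ be an orthonormal basis of the range of
${\bf1}_{[0,1]}(\DD^2)$ in degree $q$. By (13), the limit $m_\eta(p,s)$
exists, and it is the sum of the squared moduli of the means of the
$v_i$ over $Z+\eta I_\infty$.

We now compute $\sum|v_i|^2$. Multiplication by a holomorphic exponential
removes the pluriharmonic part of the weight of $\Box^\xi$. Put
$a_j=2\xi\kappa_j$. On the coefficient of $d\bar\zeta_J$, the operator
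then acts as $\sum_j\db_j^*\db_j+2\xi\kappa_J$. If $a_j>0$, the spectrum
of $\db_j^*\db_j$ consists of the Landau levels $0,a_j,2a_j,\dots$, each
of constant density $a_j/\pi$. If $a_j=0$, this operator is $-\Delta/4$.

Let $\nu(\xi,\Lambda)$ be the trace of the diagonal kernel of
${\bf1}_{[0,\Lambda]}(\Box^\xi)$ in degree $q$, multiplied by the weight.
It is independent of $\zeta$, it satisfies
$\nu(\xi,\Lambda)=\Lambda^{n-1}\nu(\xi/\Lambda,1)$, and
$$\int_0^\infty e^{-\Lambda}\nu(\xi,\Lambda)\,d\Lambda=
\sum_{|J|=q}e^{-2\xi\kappa_J}\prod_{j=1}^{n-1}
\frac{a_j}{\pi(1-e^{-a_j})}.\leqno{(14)}$$
In particular, $\nu(\xi,1)$ grows at most polynomially. By (10), the
$v_i$ are continuous and
$$\sum_i|v_i|^2=e_p(y):=\frac1{2\pi}\int_0^\infty2\xi e^{-2\xi y}
\nu(\xi,1)\,d\xi.$$
By homogeneity,
$\frac1{2\pi}\int_0^\infty\nu(\xi,\Lambda)\,d\xi=\Lambda^n\int_0^\infty e_p$.
Integrating (14) in $\xi$ therefore gives
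$n!\int_0^\infty e_p=w_q(p)/(4\pi^n)$.

Since $y$ is concave, $y\ge(1-\eta)y(Z)$ on $Z+\eta I_\infty$. Jensen's
inequality gives the upper bound for $m_\eta(p,s)$. Fatou's lemma for the
sum over $i$ gives the lower one. This proves (ii).

For (i), use the dilation $x\mapsto\sqrt\lambda(x-z)$. The dilated domains
exhaust $\CC^n$. The weak limit argument gives (11) and (13), with $\HH$
the space of all $L^2$ forms, $C_0^\infty$ as a core, and
$\DD^2=-\Delta/4$. By Plancherel's theorem,
$$m_\eta=\binom nq(2\pi)^{-2n}\int_{|\xi|\le2}|\hat k(\xi)|^2\,d\xi,$$
where $k$ is the uniform probability density on the ball of radius
$\eta$ in $\CC^n$. Since $|\hat k|\le1$, and $\hat k\to1$ as $\eta\to0$,
(i) follows.
\qed

{\bf Proof of Theorem 7.} Regard the $\kappa_j$ as functions on $D$ that
are constant along rays. The function $\varrho$ is twice differentiable
at almost every $x$. Let ${\mathcal L}_x$ be its complex Hessian there.
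If $t(x)\le1/2$, the eigenvalues of ${\mathcal L}_x$ on
$\ker\partial\varrho(x)$ are comparable to the $\kappa_j(x)$. For a
constant $b$ put
$$\Phi=t^{-2}\prod_{j=1}^{n-1}(\lambda+\kappa_j/t)\cdot
{\bf1}_{\{\kappa_q\le b\lambda t\}}.$$
We claim that, for a suitable $b$ and all large $\lambda$,
$$\det G(z)\le CM_{1/2}\Phi(z)\quad\hbox{if }\mu_q(z)\le\lambda,\
t(z)\le1/\lambda.\leqno{(15)}$$
When $q<n-1$, we assume here in addition that $t(z)\ge\lambda^{-2n-1}$.

Write $t_0=t(z)$ and $|X|_G^2=G(z)(X,X)$. Choose a complex linear map $A$
with $|AZ|_G=|Z|$. Then $\|A\|\le\lambda^{-1/2}$, and
$U=A^{-1}I_\lambda(z)$ is comparable to the unit ball. The function
$$r(Z)=-t(z+AZ)/t_0$$
is convex and $r(0)=-1$, so $-2<r<0$ on $U$. Hence $|\nabla r|\le C$ on
$\frac12U$, and the measure $\Delta r$ has mass at most $C$ there. The
pointwise Hessian is the density of the absolutely continuous part of
the distributional one \cite{EG}. So for any $L\ge1$, all
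$Z\in\frac12U$ outside a set of measure $C/L$ satisfy, with $x=z+AZ$,
$${\mathcal L}_x(X,X)\le Lt_0|X|_G^2,\qquad
|\partial\varrho(x)X|\le Ct_0|X|_G.$$

Let $X$ range over a $q$-dimensional space on which
$|X|_G^2\le2\lambda|X|^2$, and put
$$X'=X-\frac{\partial\varrho(x)X}{\partial\varrho(x)x}\,x
\in\ker\partial\varrho(x).$$
We have $2\Ree\partial\varrho(x)x=\varrho(x)\ge1/2$ and $|x|_G\le C/t_0$.
Thus $|X'|_G\le C|X|_G$ and $|X'-X|\le Ct_0\sqrt\lambda\,|X|\le|X|/2$.
The min-max principle gives
$$\kappa_q(x)\le CL\lambda\,t(x).\leqno{(16)}$$

Case I. $q=n-1$. Then $\det G(z)\le C\lambda^{n-1}t_0^{-2}$. So (15)
follows by choosing $L$ such that (16) holds on at least half of
$\frac12U$.

Case II. $q<n-1$, so that $\partial D$ is smooth. Consider the Hermitian
form
$$\Theta_Z(X)=\partial\db r(Z)(X,X)+|\partial r(Z)X|^2+\lambda|AX|^2.$$
In the original coordinates it is
${\mathcal L}_x/t_0+|\partial\varrho(x)|^2/t_0^2+\lambda\operatorname{Id}$.
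Fischer's determinant inequality, applied to $\ker\partial\varrho(x)$ and
its orthogonal complement, gives
$$\det G(z)\det\Theta_Z\le
Ct_0^{-2}\prod_{j=1}^{n-1}(\lambda+\kappa_j(x)/t_0).$$
In view of (16) with $L$ large, it suffices to find $c>0$ such that
$\det\Theta_Z\ge c$ on a subset of $\frac12U$ of measure at least $c$.

Suppose there is no such $c$. Then, along a sequence of pairs
$(z,\lambda)$ with $\lambda\to\infty$, we have $\det\Theta\to0$ in measure
on a fixed ball about $0$. Since $t_0\ge\lambda^{-2n-1}$, the derivatives
of $r$ of order $4n+3$ are $O(\lambda^{-1/2})$ on each compact set.
Moreover, $r$ is bounded on a fixed ball. So, along a subsequence, $r$
converges in $C^2_{\rm loc}(\CC^n)$ to a convex polynomial $r_\infty$, and
$\lambda|AX|^2$ converges to a form $\Theta^0(X)\ge0$. The limit of
$\det\Theta$ is a polynomial, so it vanishes identically.

Take a point $Z$ where the real Hessian of $r_\infty$ has maximal rank,
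and a null vector $X\ne0$ of the limit form at $Z$. By convexity, $X$ and
$iX$ lie in the kernel of the real Hessian. Also
$\partial r_\infty(Z)X=0$ and $\Theta^0(X)=0$. The level set of
$\nabla r_\infty$ through $Z$ is convex. By the rank theorem, near $Z$ it
is a manifold whose tangent space is that kernel. It therefore contains
a disc in $Z+\CC X$.

Hence the polynomial $r_\infty$ is constant on $Z+\CC X$. By convexity it
is also constant, equal to $-1$, on $\CC X$. Together with
$\Theta^0(X)=0$, this shows that every multiple of $X$ eventually lies in
$U$. But the sets $U$ are uniformly bounded. This contradiction proves
(15).

Let $F_R$ be the set of the points allowed in (15) with
$\lambda t\le1/R$, where $R\ge1$. Using (4), (8) and the substitution
$s=1/(\lambda t)$, we obtain
$$\int_{F_R}\det G\le C\int_{\{\lambda t\le2/R\}}\Phi\le
C\lambda^n\int_{\{\kappa_q\le2b/R\}}\int_0^{b/\kappa_q}
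\prod_{j=1}^{n-1}(1+s\kappa_j)\,ds\,d\sigma.$$
Since $1+x\le2x/(1-e^{-x})$ for $x>0$, the inner integral is at most
$Cw_q$. Thus
$$\int_{F_R}\det G\le C\lambda^n\int_{\{\kappa_q\le2b/R\}}w_q\,d\sigma.
\leqno{(17)}$$
The function $w_q$ is integrable, so $\kappa_q>0$ almost everywhere, and
the last integral tends to $0$ as $R\to\infty$. This settles the case
$q=n-1$.

In the smooth case it remains to show that, for large $\lambda$, no point
satisfies $\mu_q\le\lambda$ and $t<\lambda^{-2n-1}$. Suppose there is
one. Moving it toward $0$, we get a point $z$ with
$t(z)=\lambda^{-2n-1}$. Since $I(\theta x)\supset\theta I(x)$ for
$0<\theta\le1$, we have $\mu_q(z)\le C\lambda$.

Let $p$ be the boundary point nearest to $z$, let $\mathbf n$ be the
outer unit normal at $p$, and write $\delta=\delta(z)$. By the interior
ball condition, $p+(is-C\delta)\mathbf n\in D$ for real
$|s|\le\sqrt\delta$. Let $z_s$ be the midpoint of this point and $z$.
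Then $I(z_s)\supset\frac12I(z)$, so $\mu_q(z_s)\le C\lambda$. The
supporting hyperplane at $p$ shows that $t(z_s)\asymp\delta$, and that
$|\langle X,\mathbf n\rangle|\le C\delta$ for $X\in I(z_s)$. Hence at
least $c\delta^{-1/2}$ of the sets $z_s+\frac12I_\lambda(z_s)$ are
pairwise disjoint.

The integral of $\det G$ over each of these sets is at least $c$. They
all lie in the set $F_1$ that corresponds to $C\lambda$, for a suitable
$C$. So (17) gives $\lambda^{n+1/2}\le C\lambda^n$, which is false for
large $\lambda$. This finishes the proofs of Theorems 7 and 3.
\qed

\end{document}
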